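\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{op}{Open Problem}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\oB}{\overline B}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On the metric definition of quasiconformality in $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Linear dilatation, quasisymmetric map, quasim\"obius map, free quasiconformality, injectivity radius, global homeomorphism theorem}

\begin{abstract}
Let $2<p<\infty$, let $E$ and $E'$ be infinite-dimensional $L_p$-spaces, and let $f$ be a continuous open map of a ball of $E$ into $E'$. Assume that the linear dilatation of $f$ is at most $H$ at all sufficiently small scales, uniformly on bounded sets away from the boundary. We prove that $f$ is injective and quasisymmetric in a concentric ball of definite size, with constants depending only on $H$ and the spaces. This gives a metric definition of V\"ais\"al\"a's freely quasiconformal maps in these spaces, and an infinite-dimensional version of Zorich's global homeomorphism theorem.
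\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

Quasiconformality in $\R^n$ is a condition on infinitesimal balls, and the basic theorem of the subject says that it controls all balls. The proofs use volume and the modulus of path families, neither of which is available in infinite dimensions. V\"ais\"al\"a's theory of free quasiconformality \cite{V1,V2,V3} therefore starts from definitions which prescribe the distortion at every scale. We show that in $L_p$, $2<p<\infty$, one can still pass from small scales to all scales.

In what follows $E$ and $E'$ are real Banach spaces, all norms are written $|\cdot|$, and $B(x,r)$, $\oB(x,r)$ are the open and closed balls. For a map $f$ defined on $\oB(x,r)$ put
$$L_f(x,r)=\sup_{|x'-x|\le r}|f(x')-f(x)|,\qquad l_f(x,r)=\inf_{|x'-x|=r}|f(x')-f(x)|.$$
The \emph{linear dilatation} of $f$ at $x$ is $\limsup_{r\to0}L_f(x,r)/l_f(x,r)$. Quasisymmetric (QS), quasim\"obius (QM) and freely quasiconformal (FQC) maps are recalled in Section \ref{sec-2}.

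The Euclidean model for our results is due to Gehring \cite{G}, Zorich \cite{Z1}, and Martio, Rickman and V\"ais\"al\"a \cite{MRV}.

\begin{Thm}\label{ThmA}
Let $n\ge3$. A local homeomorphism of $B(0,1)\subset\R^n$ into $\R^n$ with linear dilatation at most $H$ is injective and $\eta$-QS in $B(0,c)$, where $c>0$ and $\eta$ depend only on $n$ and $H$. If it is defined and has this bound in all of $\R^n$, then it is a QS homeomorphism onto $\R^n$.
\end{Thm}

Heinonen and Koskela \cite{HK1,HK2} extended the implication from linear dilatation to quasisymmetry to a large class of metric measure spaces. In Banach spaces, the known distortion theorems assume global control from the beginning. Here is a typical one.

\begin{Thm}[{\cite[Theorem 7.18]{V2}}]\label{ThmB}
Let $f:D\to D'$ be a $\varphi$-FQC map of a $c$-uniform domain $D\subset E$ onto a domain $D'\subset E'$. Then $D'$ is uniform if and only if $f$ is QM, quantitatively.
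\end{Thm}

Huang, Li, Vuorinen and Wang \cite{HLVW} proved the analogue of Theorem \ref{ThmB} for coarsely quasihyperbolic maps, where the hypothesis concerns large scales only. The corresponding question for small scales goes back to the start of the theory; see \cite{V1} and the problems in \cite{V3}.

\begin{op}[V\"ais\"al\"a]\label{op1}
Does a bound on the linear dilatation imply free quasiconformality in infinite-dimensional spaces?
\end{op}

\begin{op}[Zorich \cite{Z2}]\label{op2}
Is a locally invertible map of bounded dilatation, defined on a whole infinite-dimensional space, globally invertible?
\end{op}

John \cite{J} proved global invertibility when $f$ is locally bilipschitz with a fixed constant. Zorich discusses Hilbert spaces in \cite{Z2,Z3} and remarks that the answer may depend on the space. A local-to-global problem of V\"ais\"al\"a for quasihyperbolic maps was answered negatively in \cite{HHW}.

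We treat both problems for maps whose dilatation bound holds uniformly on bounded sets.

\begin{defin}\label{def-BQC}
A continuous open map $f:D\to E'$ of a domain $D\subset E$ is \emph{boundedly $H$-quasiconformal}, briefly $H$-BQC, if for every bounded set $A\subset D$ with $\dist(A,E\setminus D)>0$ there is $\delta>0$ such that
$$L_f(x,r)\le H\,l_f(x,r)\qquad\text{for all } x\in A,\ 0<r\le\delta .$$
\end{defin}

No quantitative assumption is made on $\delta$. In $\R^n$, $n\geq2$, the BQC maps are exactly the local homeomorphisms of bounded linear dilatation. In every Banach space, FQC maps are BQC.

Our results hold for the \emph{$p$-critical} spaces of Definition \ref{def-crit}, where $2<p<\infty$. These include $\ell_p$, all infinite-dimensional spaces $L_p(\nu)$, their closed subspaces that are not isomorphic to a Hilbert space, and the Schatten class $S_p$. In the statements below, $E$ and $E'$ are $p$-critical for the same $p$.

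\begin{thm}\label{thm1}
Suppose that $f:B(x_0,R)\to E'$ is $H$-BQC. Then $f$ is injective and $\eta$-QS in $B(x_0,cR)$, where $c>0$ and $\eta$ depend only on $H$, $E$ and $E'$.
\end{thm}

\begin{thm}\label{thm2}
Every $H$-BQC map $f:E\to E'$ is an $\eta$-QS homeomorphism onto $E'$, where $\eta$ depends only on $H$, $E$ and $E'$.
\end{thm}

\begin{thm}\label{thm3}
For a homeomorphism $f:D\to D'$ between domains $D\varsubsetneq E$ and $D'\varsubsetneq E'$, the following conditions are quantitatively equivalent:

$(1)$ $f$ and $f^{-1}$ are $H$-BQC;

$(2)$ $f$ is $\varphi$-FQC.
\end{thm}

Thus Theorem \ref{ThmB} holds in these spaces under the small-scale hypothesis (1). For smooth maps we obtain an inverse function theorem with no growth condition on the derivative.

\begin{cor}\label{cor1}
Let $f:E\to E'$ be a $C^1$ map with invertible derivative and $\|f'(x)\|\,\|f'(x)^{-1}\|\le H$ for all $x$. Assume that, on each bounded set, $f'$ is uniformly continuous and $(f')^{-1}$ is bounded. Then $f$ is a QS diffeomorphism onto $E'$.
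\end{cor}

\begin{rem}
We know of no earlier result like Theorem \ref{thm1} in infinite dimensions. We do not settle Open Problems \ref{op1} and \ref{op2} under a merely pointwise bound on the dilatation, and we prove nothing for $p\le2$. Openness cannot be omitted: the map $x\mapsto(\cos x_1,\sin x_1,x_2,\dots)$ of $\ell_p$ satisfies the inequality in Definition \ref{def-BQC} and is not injective.
\end{rem}

In the proof, Lebesgue measure on a ball is replaced by the uniform measure on a high-dimensional torus inside it. At a random point of the torus, a Koebe-type inequality bounds the local stretching of $f$ by the distance from the image point to any prescribed point. We apply this to $f$, to the branches of its inverse, and to translations conjugated by $f$. The result is a quasi-isometry between half-spaces, whose boundary values are given by $f$.

The comparison of long coordinate steps with short diagonal steps on a torus in $\ell_p^n$ comes from the metric cotype of Mendel and Naor \cite{MN}. Naor \cite{N} applied it to QS embeddings. Vector-valued Bernstein inequalities related to \eqref{eq-B} are studied in \cite{EI}.

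Section \ref{sec-2} contains the preliminaries and the Koebe-type inequality. Theorem \ref{thm1} is proved in Section \ref{sec-3}, and the remaining statements in Section \ref{sec-4}.

\section{Preliminaries}\label{sec-2}

\subsection{Quasisymmetric, quasim\"obius and freely quasiconformal maps}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is \emph{$\eta$-QS} if
$$\frac{|f(a)-f(x)|}{|f(b)-f(x)|}\le\eta\Big(\frac{|a-x|}{|b-x|}\Big)$$
whenever $b\ne x$. It is \emph{$\eta$-QM} if $\tau(fQ)\le\eta(\tau(Q))$ for all quadruples $Q$ of distinct points, where
$$\tau(a,b,c,d)=\frac{|a-b|\,|c-d|}{|a-c|\,|b-d|}.$$
We say that $\eta$ is of \emph{power type} if $\eta(t)=A\max\{t^\alpha,t^{1/\alpha}\}$ with $A\ge1$ and $0<\alpha\le1$. Inverses and compositions of QS maps of power type are again of power type. If $f$ is $\eta$-QS on a set containing $\oB(x,r)$ and $x'\neq x$, then
\begin{equation}\label{eq-QS}
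\frac{L_f(x,r)}{\eta(r/|x'-x|)}\le|f(x')-f(x)|\le\eta\Big(\frac{|x'-x|}{r}\Big)L_f(x,r).
\end{equation}
A QS map sends complete sets to complete sets.

The quasihyperbolic metric $k_D$ of a domain $D\varsubsetneq E$ has length element $|dx|/d_D(x)$, where $d_D$ is the distance to $\partial D$. A homeomorphism is \emph{$\varphi$-FQC} if, on every proper subdomain, both it and its inverse have modulus of continuity $\varphi$ in the quasihyperbolic metrics. We use only the following characterization.

\begin{Thm}[{\cite[Theorem 5.10]{V1}}]\label{ThmC}
Let $f:D\to D'$ be a homeomorphism between proper subdomains. Then $f$ is $\varphi$-FQC if and only if, for some $0<q<1$ and some $\eta$, the maps $f$ and $f^{-1}$ are $\eta$-QS in all balls $B(x,q\,d_D(x))$ and $B(y,q\,d_{D'}(y))$, respectively. The equivalence is quantitative.
\end{Thm}

The next lemma is a local form of V\"ais\"al\"a's theorem that weak quasisymmetry implies quasisymmetry \cite{V3}, and we follow his argument.

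\begin{lem}\label{lem-weak}
Let $f:B(x_0,8\delta)\to E'$ be continuous and open, and suppose that $|a-x|\le|b-x|$ implies $|f(a)-f(x)|\le H|f(b)-f(x)|$. Then $f$ is $\eta$-QS in $B(x_0,\delta)$, where $\eta$ is of power type and depends only on $H$.
\end{lem}

\begin{proof}
Being open, $f$ is not locally constant, so the hypothesis makes it injective. Using midpoints we get $L_f(a,2t)\le(1+H)L_f(a,t)$ whenever $\oB(a,2t)$ lies in the domain. Let $x\in B(x_0,\delta)$, $r\le2\delta$ and $L=L_f(x,r)$. It suffices to find $K=K(H)$ with $L_f(x,r/K)\le L/2$.

For $a,b\in\oB(x,r)$ we have $|f(a)-f(b)|\ge L_f(a,|a-b|)/H$ and $L_f(a,2r)\ge L/2$. By the doubling inequality, $f^{-1}$ is uniformly continuous on $f(\oB(x,r))$. This set is therefore closed, while $f(B(x,r))$ is open. Hence some arc from $x$ to the sphere $|a-x|=r$ is mapped onto a line segment of length at most $L$.

Suppose that $L_f(x,r/K)>L/2$. Then $|f(a)-f(x)|>L/(2H)$ whenever $|a-x|\ge r/K$. Divide the part of the arc after its last exit from $B(x,r/K)$ by points $a_0,\dots,a_N$, with $N\le4H^2+1$ and $|f(a_{j+1})-f(a_j)|\le L/(4H^2)$. If $|a_{j+1}-a_j|\ge|a_j-x|$, then $|f(a_j)-f(x)|\le L/(4H)$, which is false. So $|a_{j+1}-x|\le2|a_j-x|$ for all $j$, and $K\le2^{4H^2+1}$.
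\end{proof}

\subsection{The half-space}

Let $E_+=E\times(0,\infty)$, with the length metric $d$ given by $(|dx|+|dr|)/r$. This is the quasihyperbolic metric of a half-space in $E\oplus_1\R$.

A path from $\xi=(x,r)$ to $\xi'=(x',r')$ with maximal height $t$ has length at least $\log(t^2/(rr'))+|x-x'|/t$. Hence the path which goes vertically to the height $\max\{r,r',|x-x'|/2\}$, then horizontally, and then vertically down is a geodesic. We call it the \emph{standard geodesic}. It follows that
\begin{equation}\label{eq-d}
\Big|\,d(\xi,\xi')-\log\frac{(|x-x'|+r+r')^2}{rr'}\Big|\le3 .
\end{equation}
In particular $E_+$ is Gromov hyperbolic with an absolute constant; compare \cite[Section 7]{BS}. Put
$$\langle\xi_1,\xi_2,\xi_3,\xi_4\rangle=\tfrac12\big(d(\xi_1,\xi_2)+d(\xi_3,\xi_4)-d(\xi_1,\xi_3)-d(\xi_2,\xi_4)\big).$$
This quantity changes sign when $\xi_2$ and $\xi_3$ are interchanged. By \eqref{eq-d}, for $\xi_i=(x_i,r_i)$ it differs by at most $6$ from
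\begin{equation}\label{eq-cross}
\log\frac{(|x_1-x_2|+r_1+r_2)(|x_3-x_4|+r_3+r_4)}{(|x_1-x_3|+r_1+r_3)(|x_2-x_4|+r_2+r_4)} .
\end{equation}

We need two standard facts about geodesic hyperbolic spaces. Local quasigeodesics are quasigeodesics (\cite[Chapter 3]{CDP}, \cite[Chapter 5]{GH}), and quasi-isometric embeddings quasi-preserve the above quantity (\cite[Theorem 4.4.1]{BuS}). Together they give the following statement.

\begin{Thm}\label{ThmD}
For each $L\ge1$ there are $T,L'\ge1$ with the following property. Let $K\subset E_+$ contain the standard geodesic between any two of its points, and let $\Phi:K\to E'_+$ satisfy
$$L^{-1}d(\xi,\xi')-L\le d(\Phi\xi,\Phi\xi')\le L\,d(\xi,\xi')+L$$
whenever $d(\xi,\xi')\le T$. Then
$$\langle Q\rangle/L'-L'\le\langle\Phi Q\rangle\le L'\langle Q\rangle+L'$$
for every quadruple $Q$ in $K$ with $\langle Q\rangle\ge0$.
\end{Thm}

\subsection{Critical spaces and random points}

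Let $\T=\R/2\pi\mathbb Z$, with normalized Lebesgue measure. For a function $F$ on $\T^m$ with values in a Banach space, put
$$D_jF(\psi)=F(\psi+\pi e_j)-F(\psi),\qquad P_tF(\psi)=\mathbb E\,F(\psi+tG),$$
where $G$ is a standard Gaussian vector in $\R^m$. Note that $P_sP_t=P_{\sqrt{s^2+t^2}}$.

\begin{defin}\label{def-crit}
Let $2<p<\infty$. A Banach space $E$ is \emph{$p$-critical} if there are $\kappa,\beta\ge1$ and $0<\gamma<1$ with the following two properties.

(1) For each $n$ there is a real-linear map $J_n:\ell_p^n(\mathbb C)\to E$ with $\kappa^{-1}|a|_p\le|J_na|\le|a|_p$.

(2) For all $m$, all $0<t\le1$ and all $F\in L_p(\T^m;E)$,
\begin{equation}\label{eq-B}
\Big(\sum_{j=1}^m\|D_jP_tF\|_p^p\Big)^{1/p}\le\beta\,t^{-\gamma}\|F\|_p .
\end{equation}
\end{defin}

\begin{lem}
The spaces listed in Section \ref{sec-1} are $p$-critical.
\end{lem}

\begin{proof}
They all contain $\ell_p$; for subspaces of $L_p$ this is the theorem of Kadec and Pe\l czy\'nski \cite{KP}. For scalar $F$, Parseval's identity gives
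$$\sum_j\|D_jP_tF\|_2^2\le4\sum_{k\in\mathbb Z^m}|k|^2e^{-t^2|k|^2}|\widehat F(k)|^2\le4t^{-2}\|F\|_2^2 .$$
Also $\max_j\|D_jP_tF\|_\infty\le2\|F\|_\infty$. The Riesz--Thorin theorem yields \eqref{eq-B} with $\beta=2$ and $\gamma=2/p$. By Fubini's theorem it holds for $L_p(\nu)$ and its subspaces. For matrix-valued $F$ the two endpoint bounds hold in the Hilbert--Schmidt and operator norms, and complex interpolation gives \eqref{eq-B} for $S_p$.
\end{proof}

Let $E$ be $p$-critical, and let $n$ run through the powers of $2$. The \emph{random point} of $E$ is
$$z=z(\theta)=n^{-1/p}J_n(e^{i\theta_1},\dots,e^{i\theta_n}),$$
where $\theta$ is uniform on $\T^n$. We denote its law by $\mu_n$. We have $\kappa^{-1}\le|z|\le1$, and $-z$ has the same law as $z$. An event depending on $n$ holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. For $\phi\in\R^n$,
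\begin{equation}\label{eq-step}
|z(\theta+\phi)-z(\theta)|\le n^{-1/p}|\phi|_p\le n^{-1/p}|\phi|_2 .
\end{equation}

The uniform measure on $\T^n$ is an image of the Gaussian measure under a map whose Lipschitz constant does not depend on $n$. So Gaussian concentration \cite{Le} and \eqref{eq-step} give
\begin{equation}\label{eq-conc}
\inf_n\min\{\mu_n(A_n),\mu_n(A_n')\}>0\quad\Longrightarrow\quad\dist(A_n,A_n')\to0 .
\end{equation}
Consequently, if real functions defined on sets of measure tending to $1$ have a common modulus of continuity, then their deviations from their medians tend to $0$ in probability.

\subsection{A Koebe-type inequality}

\begin{lem}\label{lem-key}
Let $E$ and $Z$ be $p$-critical, and let $\eta$ be of power type. There are $C_0\ge1$ and $h_0\in(0,1/3)$, depending only on $\eta$, $E$ and $Z$, with the following property.

Fix $0<h\le h_0$ and $M\ge1$. For each $n$, let $A_n$ be a Borel subset of the support of $\mu_n$ with $\mu_n(A_n)\to1$, and let
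$$F=F_n:\bigcup_{u\in A_n}B(u,3h)\to Z$$
satisfy $|F|\le M$. Assume that for each $u\in A_n$ the map $F$ is $\eta$-QS in $B(u,3h)$ and $L_F(u,h)\ge1/M$. Then there are numbers $s=s_n$, bounded away from $0$ and $\infty$, such that for every sequence $y=y_n$ in $Z$, w.h.p.,
\begin{enumerate}
\item[(a)] $C_0^{-1}s\le L_F(z,h)/h\le C_0s$;
\item[(b)] $|F(z)-F(z')|\le C_0s$, where $z'$ is an independent copy of $z$;
\item[(c)] $|F(z)-y|\ge C_0^{-1}s$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $C$ and $c$ are positive constants depending only on $\eta$, $E$ and $Z$. Let $\alpha$ be the exponent of $\eta$, and let $s$ be a median of $\lambda(u)=L_F(u,h)/h$ on $A_n$. If $u,u'\in A_n$ and $|u-u'|\le h$, then $\lambda(u')\le2\eta(2)\lambda(u)$. So \eqref{eq-conc} gives (a). Let $A_n'\subset A_n$ be the set where (a) holds.

Put $\omega(t)=\max\{t,h^{1-\alpha}t^\alpha\}$, and let $\phi\in\R^n$ satisfy $n^{-1/p}|\phi|_p\le t$. With $N=\lceil t/h\rceil$, each of the points $\theta+i\phi/N$, $0\le i\le N$, is uniform on $\T^n$. By \eqref{eq-QS} and \eqref{eq-step},
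\begin{equation}\label{eq-chain}
|F(z(\theta+\phi))-F(z(\theta))|\le Cs\,\omega(t)
\end{equation}
outside an event of probability at most $(N+1)(1-\mu_n(A_n'))$. Taking $\phi$ uniform in $[-\pi,\pi]^n$ gives (b).

We turn to (c). It is trivial when $|y|>M+s$, so we may assume that $y_n$ is bounded. Define $U(\theta)=F(z(\theta))-y$ if $z(\theta)\in A_n$, and $U(\theta)=0$ otherwise. These functions are uniformly bounded. If $b=b_n$ is a median of $|U|$, then $|U|-b\to0$ in probability, so $\|U\|_p=b+o(1)$. It suffices to prove that $b\ge cs$ for large $n$.

Choose a power $m$ of $2$ with $h/4<m^{-1/p}\le h/2$, and split $\{1,\dots,n\}$ into $m$ blocks of equal size. The group $\T^m$ acts on $\T^n$, its $j$th coordinate rotating all coordinates of the $j$th block. Define $D_j$ and $P_t$ on $\T^n$ through this action, and put
$$\mathcal N(V)=\Big(\sum_{j=1}^m\|D_jV\|_p^p\Big)^{1/p}.$$
Applying \eqref{eq-B} on each orbit, and using the trivial bound $\mathcal N(V)\le2m^{1/p}\|V\|_p$, we get
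\begin{equation}\label{eq-N}
\mathcal N(P_tV)\le C\min\{t^{-\gamma},h^{-1}\}\|V\|_p .
\end{equation}

Rotating one block by $\pi$ moves $z$ by a distance between $h/(2\kappa)$ and $h$. By \eqref{eq-QS} and (a), $|D_jU|\ge chs$ w.h.p. Hence, for large $n$,
\begin{equation}\label{eq-low}
\mathcal N(U)\ge cs .
\end{equation}

Rotating the blocks by $tG$ is a step as in \eqref{eq-chain}, with $t$ replaced by $t\rho$, where $\rho=m^{-1/p}|G|_p$. We have $\omega(t\rho)\le(1+\rho)\omega(t)$ and $\mathbb E\rho^p\le C$. Since $U$ is uniformly bounded, dominated convergence gives, for each fixed $t$,
\begin{equation}\label{eq-smooth}
\|U-P_tU\|_p\le Cs\,\omega(t)+o(1).
\end{equation}

Let $t_j=2^{-j}$. For integers $0\le k<K$,
$$U=P_{t_k}U+\sum_{j=k+1}^KP_{t_j}\big(U-P_{\sqrt3\,t_j}U\big)+(U-P_{t_K}U).$$
By \eqref{eq-N}, \eqref{eq-low} and \eqref{eq-smooth},
\begin{equation}\label{eq-absorb}
cs\le C2^{\gamma k}b+Cs\sum_{j>k}\min\{t_j^{-\gamma},h^{-1}\}\,\omega(t_j)+Cs\,\frac{\omega(t_K)}h+o(1).
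\end{equation}
The terms of the sum with $t_j\ge h$ are at most $t_j^{1-\gamma}$. For $t_j<h$ put $a=\alpha/2$ and bound the minimum by $t_j^{-a\gamma}h^{a-1}$. Such a term is then at most $h^{a(1-\gamma)}(t_j/h)^{\alpha-a\gamma}$. Since $\gamma<1$, the whole sum is at most
$$C\big(2^{-(1-\gamma)k}+h^{a(1-\gamma)}\big).$$
Fix $k$ and $h_0$, depending only on $\eta$, $E$ and $Z$, so that the second term on the right of \eqref{eq-absorb} is at most a quarter of the left side. Then choose $K$ so that the same holds for the third term. As $s$ is bounded away from $0$, we obtain $b\ge cs$ for large $n$.
\end{proof}

\begin{rem}\label{rem-unif}
The data in Lemma \ref{lem-key} may depend arbitrarily on $n$. Choosing a worst case for each $n$, we see that the probabilities tend to $1$ uniformly over all data with the same $h$, the same $M$ and a common lower bound for $\mu_n(A_n)$ tending to $1$. By Fubini's theorem, the lemma may therefore be applied to maps which also depend on a second, independent random point. In particular (c) holds with $y=F(z')$, so that $|F(z)-F(z')|$ is comparable to $s$ w.h.p.
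\end{rem}

\begin{rem}
Lemma \ref{lem-key} is false in Hilbert space. There, Schoenberg's embedding with $|F(x)-F(x')|^2=\varepsilon^2(1-e^{-|x-x'|^2/\varepsilon^2})$ has diameter $\varepsilon$ and is bilipschitz, with an absolute constant, on balls of radius $\varepsilon$.
\end{rem}

\section{The proof of Theorem \ref{thm1}}\label{sec-3}

\noindent{\bf Basic assumption.}\quad
After a similarity, $f$ is $H$-BQC in $B(0,4)$. By Lemma \ref{lem-weak}, $f$ is a local homeomorphism, and there is $\delta\in(0,1)$ such that $f$ is $\eta_0$-QS in $B(x,\delta)$ whenever $|x|\le2$. Here $\eta_0$ is of power type and depends only on $H$. We enlarge it so that the inverses of these restrictions are also $\eta_0$-QS. Lemma \ref{lem-key} will be used with $\eta=\eta_0\circ\eta_0$. We write $z$ and $w$ for independent random points of $E$ and $E'$.

\medskip
\noindent{\bf Constants.}\quad
The letters $C$ and $C_1$ denote constants depending only on $H$, $E$ and $E'$, and $C(T)$ may depend also on $T$. The numbers $\delta$, $\sigma$ and $h$, and the rate at which probabilities tend to $1$, may depend on $f$ and on the points under consideration.

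\subsection{Branches and lifts}

If $x,x'\in\oB(0,2)$ and $|x-x'|\le\delta/4$, then $L_f(x',\delta/4)\le2\eta_0(2)L_f(x,\delta/4)$. Chaining this inequality and using \eqref{eq-QS}, we see that $L_f(\cdot,r)$ is bounded away from $0$ and $\infty$ on $\oB(0,2)$ for each $r<\delta$. It also follows that $f$ is bounded and uniformly continuous there.

For $|a|\le2$, the set $f(B(a,\delta/2))$ is open and $f(\oB(a,\delta/2))$ is closed. Hence there is $\sigma>0$, independent of $a$, such that $f^{-1}$ has an $\eta_0$-QS branch
$$g_a:B(f(a),\sigma)\to B(a,\delta/2),\qquad g_a(f(a))=a .$$
For each $\varepsilon<\sigma$, the numbers $L_{g_a}(f(a),\varepsilon)$, $|a|\le1$, are bounded away from $0$, because $f$ is uniformly continuous.

A \emph{lift} of a path $\Gamma$ in $E'$ is a path $\widetilde\Gamma$ with $f\circ\widetilde\Gamma=\Gamma$. A lift is determined by its initial point. Lifts are also stable, in the following sense.

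\medskip
\noindent$(\ast)$\quad
\emph{Let $\widetilde\Gamma$ be a lift of $\Gamma$ lying in $\oB(0,2)$, and let $\Gamma_1$ be a path with $|\Gamma_1(t)-\Gamma(t)|<\sigma$ for all $t$. Then $t\mapsto g_{\widetilde\Gamma(t)}(\Gamma_1(t))$ is a lift of $\Gamma_1$. It starts at the unique preimage of $\Gamma_1(0)$ in $B(\widetilde\Gamma(0),\delta)$.}

\medskip
Indeed, for $t'$ near $t$, the points $g_{\widetilde\Gamma(t')}(\Gamma_1(t'))$ and $g_{\widetilde\Gamma(t)}(\Gamma_1(t'))$ both lie in $B(\widetilde\Gamma(t),\delta)$, where $f$ is injective. So they coincide, which proves continuity. Property $(\ast)$ also shows that the events considered below are Borel.

\subsection{Several lemmas}

Let
$$\Omega=\{(x,r)\in E_+:\ |x|\le1/4,\ r\le1/4\}.$$
This set is convex and contains the standard geodesics between its points. For $\xi=(x,r)\in\Omega$ put $P(\xi)=f(x+rz)$. Apply Lemma \ref{lem-key} to $F(u)=f(x+ru)$ with $h=h_*=\min\{h_0,\delta/3\}$, and call the resulting numbers $s(\xi)$. They depend on $n$ but are not random.

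By Remark \ref{rem-unif}, every smaller value of $h$ leads to comparable numbers. Hence, for each fixed $h\le h_*$ and each sequence $y=y_n$, w.h.p.,
\begin{equation}\label{eq-s}
C^{-1}h\,s(\xi)\le L_f(x+rz,hr)\le Ch\,s(\xi),\qquad s(\xi)\le C|P(\xi)-y| .
\end{equation}
We study the random map
$$\Phi:\Omega\to E'_+,\qquad\Phi(\xi)=(P(\xi),s(\xi)).$$

\begin{lem}\label{lem-upper}
Let $\xi,\xi'\in\Omega$.

$(1)$ If $d(\xi,\xi')\le T$, then w.h.p. $|P(\xi')-P(\xi)|+s(\xi')\le C(T)s(\xi)$.

$(2)$ W.h.p., $d(\Phi\xi,\Phi\xi')\le C(d(\xi,\xi')+1)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-key}(b) and Fubini's theorem, there are points $y=y_n$ such that $|P(\xi)-y|\le Cs(\xi)$ w.h.p. Let $h=h_*$. The straight segment from $\xi$ to $\xi'$ has length at most $C(T)$ in $E_+$. So it can be divided by points $\xi_i=(x_i,r_i)$, $0\le i\le N$, with $N\le C(T)/h$ and
$$|x_{i+1}-x_i|+|r_{i+1}-r_i|\le hr_i .$$
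By \eqref{eq-s}, w.h.p.,
$$|P(\xi_{i+1})-P(\xi_i)|\le L_f(x_i+r_iz,hr_i)\le Ch\,|P(\xi_i)-y|$$
for all $i$. Hence $|P(\xi')-y|\le(1+Ch)^NCs(\xi)\le C(T)s(\xi)$. Together with \eqref{eq-s} for $\xi'$, this proves (1).

If $d(\xi,\xi')\le1$, apply (1) in both directions and use \eqref{eq-d}. This gives $d(\Phi\xi,\Phi\xi')\le C$ w.h.p. Statement (2) follows by subdividing the standard geodesic.
\end{proof}

The reverse inequality is obtained by lifting a detour through a random point of $E'$.

\begin{lem}\label{lem-lift}
There is $C_1$ with the following property. Let $\xi=(x,r)$ and $\xi'=(x',r')$ lie in $\Omega$, and write $P,P',s,s'$ for $P(\xi),P(\xi'),s(\xi),s(\xi')$. Let $S=S_n$ and $\Delta=\Delta_n$ be bounded sequences such that $S\ge s$ and, w.h.p., $|P-P'|\le\Delta$. Put
$$\Lambda=1+\log(1+S/s)+\log(1+S/s')+\Delta/S,$$
and assume that $e^{C_1\Lambda}r\le1/2$ for all large $n$. Then w.h.p. the polygonal path $\Gamma$ with vertices
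$$P,\qquad P+Sw,\qquad P'+Sw,\qquad P'$$
has a lift which starts at $x+rz$ and stays in $\oB(x,e^{C_1\Lambda}r)$.
\end{lem}

\begin{proof}
Parametrize each side of $\Gamma$ affinely on a fixed interval. To each parameter value we assign a nonrandom \emph{height} $b$:
\begin{itemize}
\item $b=\max\{t,s\}$ at the point $P+tw$ of the first side;
\item $b=S$ on the second side;
\item $b=\max\{t,s'\}$ at the point $P'+tw$ of the third side.
\end{itemize}
The heights are bounded away from $0$ and $\infty$, uniformly in $n$.

The path $\Gamma$ and the initial point $x+rz$ make sense when $z$ and $w$ are replaced by nearby vectors. Fix $h\le h_*$, independent of $n$, so small that $3hb<\sigma$ for all heights, and that moving $z$ or $w$ by less than $3h$ moves $\Gamma$ uniformly by less than $\sigma$. This is possible since $f$ is uniformly continuous.

Divide $\Gamma$ at nonrandom parameter values into $N\le C\Lambda/h$ straight pieces so that, w.h.p., the piece starting at the $i$th division point $q_i$ has length at most $hb_i$. Here $b_i$ is the height at $q_i$. On the first and third sides this is done by changing $t$ by $hb_i$ at each step. On the second side we use equal steps. Note that $N$ is bounded as $n\to\infty$.

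\begin{claim}\label{claim}
Suppose that w.h.p. the part of $\Gamma$ up to $q_i$ has a lift in $\oB(0,1)$ starting at $x+rz$. Let $a_i$ be its endpoint, and let $g=g_{a_i}$. Then w.h.p.
$$L_g(q_i,hb_i)\le Ch\,|a_i-x| .$$
\end{claim}

Call $(z,w)$ \emph{good} if the lift in the claim exists. We distinguish two cases.

\emph{Case 1: $b_i$ is the coefficient of $w$ in $q_i$.} Freeze $z$, and let $F(v)$ be the endpoint of the lift when $w$ is replaced by $v$. By $(\ast)$, if $(z,w)$ is good, then $F$ is defined in $B(w,3h)$, and there
$$F(v)=g\big(q_i+b_i(v-w)\big).$$
Thus $F$ is single-valued on the union of these balls and $\eta_0$-QS in each of them. Moreover $F$ is bounded, and $L_F(w,h)=L_g(q_i,hb_i)$ is bounded below. Apply Lemma \ref{lem-key}(a) and (c) with $y=x$, and Remark \ref{rem-unif}. We get $L_F(w,h)\le Ch|a_i-x|$ w.h.p., as required.

\emph{Case 2: $q_i=P+tw$ and $b_i=s$, or $q_i=P'+tw$ and $b_i=s'$.} We treat the second alternative; for the first, omit the primes. Freeze $w$, and let $F(u)$ be the endpoint of the lift when $z$ is replaced by $u$. By $(\ast)$, if $(z,w)$ is good, then for $u\in B(z,3h)$
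$$F(u)=g\big(f(x'+r'u)+tw\big).$$
This map is $\eta_0\circ\eta_0$-QS in $B(z,3h)$. It is bounded, and $L_F(z,h)$ is bounded below. As in Case 1, $L_F(z,h)\le Ch|a_i-x|$ w.h.p.

Take $u$ with $|u-z|=h$. By \eqref{eq-QS} and \eqref{eq-s}, w.h.p.\ $|f(x'+r'u)-P'|\ge hs'/C$. Applying \eqref{eq-QS} to $g$ gives
$$L_g(q_i,hs')\le C|F(u)-F(z)|\le CL_F(z,h).$$
This proves Claim \ref{claim}.

\medskip
The branch $g$ extends the lift over the next piece. By the claim, w.h.p.\ the extension stays within distance $(1+Ch)|a_i-x|$ of $x$. We start with $|a_0-x|\le r$, and $(1+Ch)^N\le e^{C_1\Lambda}$ for a suitable $C_1$. The hypothesis $e^{C_1\Lambda}r\le1/2$ therefore keeps the lift in $\oB(0,1)$ at every stage. The lemma follows by induction on $i$.
\end{proof}

\begin{lem}\label{lem-lower}
For every $T\ge1$ there is $c(T)\in(0,1/4]$, depending only on $T$, $H$, $E$ and $E'$, with the following property. If $\xi=(x,r)$ and $\xi'=(x',r')$ lie in $\Omega$, with $r,r'\le c(T)$ and $d(\xi,\xi')\le T$, then w.h.p.
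$$d(\xi,\xi')\le C\big(d(\Phi\xi,\Phi\xi')+1\big).$$
The constant $C$ does not depend on $T$.
\end{lem}

\begin{proof}
We keep the notation of Lemma \ref{lem-lift}. Let $\Delta$ be the sum of $s$ and a median of $|P-P'|$, and let $S=\Delta+s'$. By concentration, $|P-P'|\le\Delta\le|P-P'|+2s$ w.h.p. So \eqref{eq-d} gives, w.h.p.,
\begin{equation}\label{eq-Lambda}
\Lambda\le C\big(d(\Phi\xi,\Phi\xi')+1\big).
\end{equation}

Since $f$ is not yet known to be injective, we must identify the endpoint of the lift of $\Gamma$. For $0\le t\le1$ let $\xi_t=(x_t,r_t)=(1-t)\xi+t\xi'$. Let $\Gamma_t$ be the polygonal path with vertices
$$P,\qquad P+Sw,\qquad P(\xi_t)+Sw,\qquad P(\xi_t).$$
We have $d(\xi,\xi_t)\le C(T)$. By Lemma \ref{lem-upper}(1), for each fixed $t$ the numbers $s$, $s(\xi_t)$ and $S$ are comparable up to a factor $C(T)$ for large $n$, and $|P-P(\xi_t)|\le C(T)s$ w.h.p. Hence the quantity $\Lambda$ belonging to $\Gamma_t$ is at most $C(T)$. If $c(T)$ is small enough, Lemma \ref{lem-lift} applies to each $\Gamma_t$.

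By uniform continuity there is a finite set of parameters, independent of $n$, $z$ and $w$, such that every $\Gamma_t$ is uniformly within $\sigma/2$ of one of the corresponding paths. W.h.p.\ these finitely many paths have lifts in $\oB(0,1)$ starting at $x+rz$. By $(\ast)$, every $\Gamma_t$ then has a lift starting at $x+rz$, and its endpoint $a(t)$ depends continuously on $t$.

The path $\Gamma_0$ retraces itself, so $a(0)=x+rz$. Thus $a(t)$ and $x_t+r_tz$ are lifts of $t\mapsto P(\xi_t)$ with the same initial point, and they coincide. In particular the lift of $\Gamma=\Gamma_1$ ends at $x'+r'z$. Lemma \ref{lem-lift} now gives, w.h.p.,
$$|x'+r'z-x|\le e^{C_1\Lambda}r .$$

For large $n$ this inequality holds for some $z$ and for $-z$ simultaneously. Since $|z|\ge\kappa^{-1}$, we get $|x-x'|+r+r'\le Ce^{C_1\Lambda}r$. By \eqref{eq-Lambda}, w.h.p.,
$$\log\frac{|x-x'|+r+r'}{r}\le C\big(d(\Phi\xi,\Phi\xi')+1\big).$$
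Interchange $\xi$ and $\xi'$, add the two inequalities, and use \eqref{eq-d}.
\end{proof}

\begin{lem}\label{lem-QM}
There are $c_1>0$ and $\eta_1$, depending only on $H$, $E$ and $E'$, such that $f$ is injective and $\eta_1$-QM in $B(0,c_1)$.
\end{lem}

\begin{proof}
Choose $L$ large in terms of the constants $C$ in Lemmas \ref{lem-upper}(2) and \ref{lem-lower}. Let $T$ and $L'$ be given by Theorem \ref{ThmD}, and put $c_1=c(T+2)$.

Let $x_1,\dots,x_4$ be distinct points of $B(0,c_1)$, let $V$ be their linear span, and let $0<\varepsilon<\min\{c_1,\delta\}$. The set
$$K=\{(x,r):\ x\in V,\ |x|\le c_1,\ \varepsilon\le r\le c_1\}$$
is compact and contains the standard geodesics between its points. Take a finite $1$-net of $K$ containing the four points $\xi_i=(x_i,\varepsilon)$. For large $n$ we can fix $z$ so that Lemma \ref{lem-upper}(2) and Lemma \ref{lem-lower} hold for all pairs of net points at distance at most $T+2$.

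Extend $\Phi$ from the net to $K$ by using a nearest net point. By the choice of $L$, the extension satisfies the hypothesis of Theorem \ref{ThmD}. So the conclusion of that theorem holds for $(\xi_1,\dots,\xi_4)$ and its permutations.

Now let $\varepsilon\to0$. We have $|P(\xi_i)-f(x_i)|\le L_f(x_i,\varepsilon)$. By Remark \ref{rem-unif}, we may also take $n$ so large that $s(\xi_i)\le CL_f(x_i,\varepsilon)$. Hence $\Phi\xi_i\to(f(x_i),0)$.

Suppose that $f(x_1)=f(x_2)$. Choose $x_3$ close to $x_1$ and $x_4$ close to $x_2$, so that $f(x_3)\ne f(x_1)$ and $f(x_4)\ne f(x_2)$. Then \eqref{eq-cross} stays bounded for the points $\xi_i$ and tends to $-\infty$ for their images. This contradicts Theorem \ref{ThmD}, so $f$ is injective in $B(0,c_1)$.

For arbitrary distinct $x_1,\dots,x_4$, the expressions \eqref{eq-cross} for the points and for their images now converge to the logarithms of the two cross ratios. Theorem \ref{ThmD} shows that $f$ is $\eta_1$-QM with $\eta_1(t)=C\max\{t^{L'},t^{1/L'}\}$.
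\end{proof}

\subsection{The proof of Theorem \ref{thm1}}

It remains to pass from QM to QS. Let $\rho=c_1/2$, $y_0=f(0)$ and $M=L_f(0,\rho)$. The branches $g_a$ have a fixed radius, and $f$ is bounded on $\oB(0,\rho)$. So a ray in $E'$ starting at $f(a)$, where $|a|<\rho$, can be lifted from $a$ until the lift meets the sphere $|x|=\rho$.

Choose $a$ with $|a|<\rho$ and $|f(a)-y_0|>M/2$, and lift the ray from $f(a)$ pointing away from $y_0$. This gives $b$ with $|b|=\rho$ and $|f(b)-y_0|\ge M/2$. Lifting the ray from $y_0$ in the opposite direction gives $b'$ with $|b'|=\rho$ and $|f(b')-f(b)|\ge M/2$.

Let $0<|x|\le\varepsilon\rho$, where $\varepsilon\le1/2$. Then $\tau(0,x,b',b)\le4\varepsilon$, while the cross ratio of the images is at least $|f(x)-y_0|/(4M)$. Fix $\varepsilon$ with $\eta_1(4\varepsilon)\le1/16$. Then $|f(x)-y_0|\le M/4$. Therefore, for all $x\in B(0,\varepsilon\rho)$,
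$$M/4\le|f(x)-f(b)|\le2M,\qquad\rho/2\le|x-b|\le2\rho .$$
For distinct $x,a_1,a_2\in B(0,\varepsilon\rho)$, the QM inequality for $(x,a_1,a_2,b)$ yields
$$\frac{|f(a_1)-f(x)|}{|f(a_2)-f(x)|}\le8\,\eta_1\Big(4\,\frac{|a_1-x|}{|a_2-x|}\Big).$$
Theorem \ref{thm1} follows, with $c=\varepsilon c_1/8$ and $\eta(t)=8\eta_1(4t)$. \qed

\section{The proofs of Theorems \ref{thm2} and \ref{thm3} and Corollary \ref{cor1}}\label{sec-4}

\subsection{The proof of Theorem \ref{thm2}}
Apply Theorem \ref{thm1} to $B(0,R)$ and let $R\to\infty$. This shows that $f$ is an $\eta$-QS embedding of $E$. Its image is complete, hence closed, and it is open by assumption. So $f(E)=E'$. \qed

\subsection{The proof of Theorem \ref{thm3}}
Assume (1). By Theorem \ref{thm1}, $f$ is $\eta$-QS in every ball $B(x,c\,d_D(x))$, and $f^{-1}$ is $\eta$-QS in every ball $B(y,c\,d_{D'}(y))$. Theorem \ref{ThmC} gives (2).

Conversely, assume (2), and let $q$ and $\eta$ be as in Theorem \ref{ThmC}. Then $L_f(x,r)\le\eta(1)\,l_f(x,r)$ for $r<q\,d_D(x)$, and the same holds for $f^{-1}$. This gives (1) with $H=\eta(1)$. \qed

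\subsection{The proof of Corollary \ref{cor1}}
The map $f$ is open by the inverse function theorem. Uniformly for $x$ in a bounded set,
$$L_f(x,r)\le\big(\|f'(x)\|+o(1)\big)r,\qquad l_f(x,r)\ge\big(\|f'(x)^{-1}\|^{-1}-o(1)\big)r$$
as $r\to0$. Since $\|f'(x)^{-1}\|$ is bounded on that set, $f$ is $2H$-BQC. Theorem \ref{thm2} applies. \qed

\end{document}
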